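\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,mdframed}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{inftheorem}{Informal Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\STAT}{\mathrm{STAT}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\be}{\mathbf{e}}

\title{Polytopes Are Hard in Gaussian Space:\\
Lower Bounds for Unknown Truncation and for Noiseless Learning}
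\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the estimation of a Gaussian whose samples are observed only inside an \emph{unknown} polytope. Lee, Mehrotra, and Zampetakis (FOCS'24) asked which survival sets admit $\poly(d/\eps)$-time estimation, and a constant number of halfspaces is now known to be tractable. For an intersection of $k$ halfspaces, their algorithm has $\log k$ in the exponent. The same factor has appeared in PAC learning of Gaussian polytopes since Klivans, O'Donnell, and Servedio (FOCS'08), but was known to be necessary only with noisy labels. This leaves two questions:
\begin{center}\itshape
Can we estimate a Gaussian truncated to $d$ unknown halfspaces in $\poly(d/\eps)$ time?\\[3pt]
Can we learn such a set in polynomial time from noiseless labeled Gaussian examples?
\end{center}
We answer both in the negative for statistical query (SQ) algorithms. For all $d\ge k$, each of the following tasks has SQ complexity $k^{\Omega(\log k/(\log\log k)^5)}$:
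\begin{enumerate}
\item estimating the mean of $\cN(\mu,I_d)$ to error $1/k$ from samples truncated to an unknown intersection of $k$ halfspaces of mass at least $0.49$; and
\item learning an intersection of $k$ halfspaces to error $0.49$ under $\cN(0,I_d)$, with no label noise.
\end{enumerate}
The second bound matches the known $\poly(d)\cdot k^{O(\log k)}$ algorithms up to $\log\log k$ factors in the exponent. Our main tool is a polytope with few facets whose low-degree Gaussian moments equal, exactly, those of the exponential of a quartic polynomial.
\end{abstract}

\section{Introduction}

Data are \emph{truncated} when a point is recorded only if it lies in some \emph{survival set} $S^\star$. Correcting for truncation is a classical task in statistics and econometrics \cite{Fis31,Mad83}. Selection is often governed by a list of linear requirements, such as caps, cutoffs and budgets. The survival set is then a polytope, and the analyst may not know the list.

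In high dimensions, Daskalakis, Gouleakis, Tzamos, and Zampetakis \cite{DGTZ18} estimate a truncated Gaussian in polynomial time when $S^\star$ is known. Kontonis, Tzamos, and Zampetakis \cite{KTZ19} began the study of unknown $S^\star$. Their results show that if $S^\star$ has constant mass and is an intersection of $k$ halfspaces, then $\poly(dk/\eps)$ samples suffice for accuracy $\eps$. Running time is less well understood. Lee, Mehrotra, and Zampetakis \cite{LMZ24} handle such sets in time $d^{O(\log k)\cdot\poly(1/\eps)}$. They ask which restricted families allow time $\poly(d/\eps)$, and achieve it for one halfspace and for axis-aligned boxes. V\'ari-Kakas and Wiedmer \cite{VW26} recently obtained time $d^{O(k)}/\eps^2$ for every Boolean function of $k$ halfspaces. Neither general bound is polynomial once $k$ grows. The known computational lower bound \cite{DKPZ24} uses non-convex sets and so says nothing about polytopes.

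\begin{mdframed}
\textbf{Question 1:} Can a Gaussian be estimated in $\poly(d/\eps)$ time when the survival set is an unknown intersection of $\poly(d)$ halfspaces?
\end{mdframed}

Behind this lies an older problem. Suppose that the Gaussian is known and that we see correctly labeled points on both sides of the boundary. Learning an intersection of halfspaces in this setting goes back to \cite{Bau90,BK97}. For constant error, Klivans, O'Donnell, and Servedio \cite{KOS08} gave a $d^{O(\log k)}$ algorithm, and Vempala \cite{Vem10} improved it to $\poly(d)\cdot k^{O(\log k)}$. To our knowledge, every superpolynomial lower bound for this class uses either noisy labels or a specially designed distribution of examples.

\begin{mdframed}
\textbf{Question 2:} Can intersections of $k$ halfspaces be learned in $\poly(d,k)$ time from noiseless examples drawn from $\cN(0,I_d)$?
\end{mdframed}

\paragraph{Summary of Our Results.}
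We rule out polynomial-time algorithms for both problems in the statistical query (SQ) model \cite{Kea98}, which captures moment, spectral, regression and gradient methods. Both bounds are quasi-polynomial and come from one construction.

\subsection{Our Contributions}

We say that a task has \emph{SQ complexity at least $T$} if every SQ algorithm for it makes at least $T$ queries or needs tolerance at most $1/T$. Simulating a query of tolerance $1/T$ by averaging takes about $T^2$ samples.

\subsubsection*{Estimation With an Unknown Polytope}

\begin{inftheorem}[see Theorem~\ref{thm:main}]\label{inf:est}
Let $d\ge k$. Estimating $\mu$ to Euclidean error $1/k$ from samples of $\cN(\mu,I_d)$, truncated to an unknown intersection of $k$ halfspaces of mass at least $0.49$, has SQ complexity $k^{\Omega(\log k/(\log\log k)^5)}$.
\end{inftheorem}

Taking $k=d$ answers Question 1. The obstacle is computational, since polynomially many samples determine $\mu$ to this accuracy.

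\subsubsection*{Learning Polytopes Without Noise}

\begin{inftheorem}[see Theorem~\ref{thm:main}]\label{inf:pac}
Let $d\ge k$. Learning an intersection of $k$ halfspaces to error $0.49$ under $\cN(0,I_d)$ has SQ complexity $k^{\Omega(\log k/(\log\log k)^5)}$. The labels are noiseless, and the learner may output any hypothesis.
\end{inftheorem}

This answers Question 2. It also shows that the algorithms of \cite{KOS08} (for $d=k$) and \cite{Vem10} have the right exponent up to $\log\log k$ factors. Table~\ref{tab} compares our results with earlier work.

\begin{table}[ht]
\centering\small
\begin{tabular}{lll}
\toprule
Task, for intersections of $k$ halfspaces & Algorithms & SQ lower bound\\
\midrule
Agnostic learning, constant error & $d^{O(\log k)}$ \cite{KOS08} & $d^{\widetilde\Omega(\log k)}$ \cite{HSSV22}\\
Noiseless learning, constant error & $\poly(d)\,k^{O(\log k)}$ \cite{Vem10} & $k^{\widetilde\Omega(\log k)}$, this work\\
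Estimation with unknown truncation & $d^{O(\log k)\poly(1/\eps)}$ \cite{LMZ24} & $k^{\widetilde\Omega(\log k)}$ at $\eps=1/k$, this work\\
 & $d^{O(k)}/\eps^2$ \cite{VW26} & \\
\bottomrule
\end{tabular}
\caption{Results for Gaussian data. The lower bounds assume that $d$ is large enough relative to $k$; for ours, $d\ge k$ suffices. The notation $\widetilde\Omega$ hides powers of $\log\log k$.}\label{tab}
\end{table}

\paragraph{What remains open.}
Our bounds are for SQ algorithms, and we give no reduction from a cryptographic assumption. The proof of Informal Theorem~\ref{inf:est} works at accuracy $k^{-o(1)}$, but it does not reach constant accuracy.

\section{Preliminaries}

\paragraph{Notation.}
We write $|x|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm and $\|\cdot\|_F$ for the Frobenius norm. The standard Gaussian measure on the space at hand is $\gamma$, and $\phi$ is the univariate standard Gaussian density. For functions, $\|f\|_q$ and $\ip fg$ are taken with respect to $\gamma$. A \emph{$k$-polytope} is an intersection of at most $k$ closed halfspaces; it may be unbounded. The letters $c,C$ denote positive absolute constants that may change between occurrences. Throughout, $d$ is sufficiently large, and $o(1)$ refers to $d\to\infty$.

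\paragraph{Statistical Queries.}
Given a function $q$ with values in $[-1,1]$, the oracle $\STAT(\tau)$ for a distribution $P$ returns any number within $\tau$ of $\E_Pq$. Queries may be adaptive. In estimation, $P$ is the truncated Gaussian. In learning, $P$ is the law of $(x,\ind_K(x))$ with $x\sim\gamma$. We use the standard correlation argument \cite{BFJKMR94,Szo09,FGRVX17} in the following form.

\begin{lemma}\label{lem:count}
Let $(g_i)$ satisfy $\|g_i\|_2\le1$ and $|\ip{g_i}{g_j}|\le\eta$ for $i\ne j$. If $\|q\|_2\le5$ and $\tau^2\ge50\eta$, then at most $50/\tau^2$ indices satisfy $|\ip q{g_i}|>\tau$.
\end{lemma}
\begin{proof}
Sum $m$ such functions $g_i$, each with the sign of $\ip q{g_i}$. Cauchy--Schwarz gives $m^2\tau^2\le25(m+m^2\eta)\le25m+m^2\tau^2/2$.
\end{proof}

\paragraph{Gaussian Analysis.}
The $j$-th \emph{chaos} is the span of the Hermite polynomials of total degree $j$. The following facts are Nelson's hypercontractivity theorem and basic properties of conditional expectation; see \cite{Jan97}.

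\begin{fact}\label{fact:hyper}
Let $X$ and $Y$ be the projections of a standard Gaussian vector onto two subspaces. Suppose $|\ip u{u'}|\le\sigma\le1$ for all unit vectors $u$ in the first and $u'$ in the second. Then:
\begin{enumerate}
\item $\E[f(X)g(Y)]\le\|f\|_{1+\sigma}\|g\|_{1+\sigma}$.
\item If $f$ lies in the $j$-th chaos, so does $\E[f(X)\mid Y]$, and its $L^2$ norm is at most $\sigma^j\|f\|_2$.
\item If $f$ lies in the $j$-th chaos and $q\ge2$, then $\|f\|_q\le q^{j/2}\|f\|_2$.
\end{enumerate}
\end{fact}

We also use the inequality of A.~A.~Markov: a polynomial $q$ of degree at most $m$ satisfies $\max_{[0,1]}|q'|\le2m^2\max_{[0,1]}|q|$.

\section{Technical Overview}

This section is informal. The proofs are in Sections~\ref{sec:param} to~\ref{sec:sq} and Appendix~\ref{app}.

\subsection{Outline of Proofs}

The usual route to a Gaussian SQ lower bound hides one direction in which the data match many Gaussian moments \cite{DKS17}. Convexity obstructs this route. Truncation to a convex set lowers the variance in the relevant directions, so second moments reveal them \cite{Vem10}. We therefore make every direction equally relevant and hide the arrangement of the facets. The goal is a polytope that looks, to statistical queries, like a \emph{radial} function $\psi\approx1/2$. Its rotations are then indistinguishable from one another.

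\begin{description}
\item[Section~\ref{sec:design}:] We choose $N=\poly(d)$ nearly orthogonal subspaces of dimension $L=\mathrm{polylog}(d)$, called \emph{blocks}. We weight them so that any fixed quadratic polynomial in the squared norm of the projection, summed over the blocks, is radial. Hence a radial function $\psi$ factors exactly into $N$ terms of the form $\exp(-p\,\pi)$, one per block, where $p\approx1/N$ and $\pi$ is a radial quartic on $\R^L$.
\item[Section~\ref{sec:block}:] We replace each factor by the indicator of a polytope in $\R^L$ with the same moments up to degree $t\approx\log d/\log\log d$. This is the main step.
\item[Section~\ref{sec:decouple}:] We show that each replacement is almost invisible to all the other blocks, in this copy and in any rotated copy. The error is $d^{-\Omega(t)}$.
\end{description}

Making degree-$t$ moments isotropic by spreading out facets directly would take about $d^{t/2}$ of them. Here isotropy in $\R^d$ is needed only in degree four. The higher degrees are cancelled inside the blocks, where there are only $L^{O(t)}\le\poly(d)$ constraints.

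\subsection{Detailed Overview of the Construction in One Block}

\paragraph{A. Random halfspaces are not enough.}
Let $R$ be the normalized length of a point $z\in\R^L$. A suitable random halfspace removes $z$ with probability proportional to $R^\beta$. Since it must remove very little mass, $\beta$ is of order $\log d$ or more. Independent halfspaces produce positive combinations of such powers. These have positive derivatives of every low order, so they cannot imitate a quartic.

\paragraph{B. A polyhedral substitute for the norm.}
The maximum $M(z)$ of many random linear forms is convex and closely tracks $R$. If $h$ is concave, non-increasing and piecewise linear, then $\{z:\ip az\le h(M(z))\}$ is still a polytope. It removes $z$ with probability proportional to $R^\beta\,\E\,h(M(z))^{-\beta}$. Choosing $h(s)^{-\beta}=s^{-\beta}\cdot(\text{a quartic in }s)$ cancels the factor $R^\beta$. This $h$ is concave only near $s=1$, so it has to be changed elsewhere. We repair the resulting error by a small oscillating correction (Lemma~\ref{lem:profile}).

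\paragraph{C. From approximate to exact moments.}
Intersecting many such random polytopes matches the moments up to an inverse polynomial error, which an efficient algorithm could still detect. We remove this error by shifting some plain halfspaces that were included for this purpose. Brouwer's theorem supplies the shifts. The same step absorbs a small linear tilt, which is how we hide the mean.

\section{Related Works}

\paragraph{Learning From Truncated Data.}
Beyond the works above, Liu, Sridharan, Steurer, and Wiedmer \cite{LSSW26} obtain optimal sample complexity for one unknown halfspace. The closest lower bound to Informal Theorem~\ref{inf:est} is that of Diakonikolas, Kane, Pittas, and Zarifis \cite{DKPZ24}. It is also an SQ bound, and its survival sets are complements of unions of rectangles. The lower bound in \cite{VW26} is information-theoretic and concerns polynomial threshold functions.

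\paragraph{Learning Intersections of Halfspaces.}
Hardness is known for worst-case distributions of examples \cite{KS09,DV21,Tie24}. Under the Gaussian, SQ lower bounds are known for agnostic learning \cite{DKPZ21,HSSV22}. The closest work to Informal Theorem~\ref{inf:pac} is that of Hsu, Sanford, Servedio, and Vlatakis-Gkaragkounis \cite{HSSV22}. There, noisy labels match moments and need only correlate with a polytope. In our setting the polytope itself must match them. By contrast, positive combinations of ReLUs can be learned to constant accuracy in polynomial time under the Gaussian \cite{DK24}.

\paragraph{Techniques.}
Moment matching followed by a random rotation is due to Diakonikolas, Kane, and Stewart \cite{DKS17}. Polytopes with random facets were used by Nazarov \cite{Naz03}. Our nested maxima were suggested by Derrida's generalized random energy model \cite{Der85}. Topological arguments for exact moment matching appear in the theory of spherical designs \cite{BRV13}.

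\section{Parameters and the Target Profile}\label{sec:param}

Let $\ell=\ln d$, and fix
\[
L=\lceil\ell^4\rceil,\qquad t=\Big\lfloor\frac{10^{-4}\ell}{\ln\ell}\Big\rfloor,\qquad N=d^{10},\qquad p=\frac{\ln2}N,\qquad A=d^{1/100},
\]
\[
\beta=2\lceil50\ell\rceil,\qquad\lambda=C_1\beta\ln\ell .
\]
Here $C_1\ge200$ is an absolute constant, fixed in Appendix~\ref{app:profile}. For $z\in\R^L$, let $R=R(z)=|z|/\sqrt L$, and define the shell
\[
W=\{z\in\R^L:|\ln R(z)|\le1/\lambda\}.
\]
Concentration of the Gaussian norm gives
\begin{equation}\label{eq:shell}
\gamma(W^c)\le2e^{-cL/\lambda^2}\le\exp(-\ell^{3/2}).
\end{equation}
Let $F$ be a Fr\'echet variable, with $\Pr[F\le s]=\exp(-s^{-\lambda})$ for $s>0$. Define
\[
\xi(s)=\tfrac\beta2(s^2-1),\qquad\pi_0(s)=1+2\xi(s)+4\xi(s)^2,\qquad\pi(s)=\E\big[F^{-\beta}\pi_0(sF)\big].
\]
We also view $\xi$ and $\pi$ as functions on $\R^L$, by evaluating them at $R(z)$.

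\begin{lemma}\label{lem:pi}
We have $\pi=c_0+c_1\xi+c_2\xi^2$ with $(c_0,c_1,c_2)=(1,2,4)+o(1)$. Consequently:
\begin{enumerate}
\item $\pi$ is a linear combination of $1$, $|z|^2$ and $|z|^4$, and $\pi\ge(1+\xi^2)/3$.
\item $\|\pi-1\|_4=o(1)$. On $W$, both $\pi$ and $R^\beta$ equal $1+o(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $F=X^{-1/\lambda}$ with $X$ standard exponential. Since $\beta/\lambda\to0$, the variables $F^{-\beta}$, $F^2$ and $\xi(F)$ converge to $1$, $1$ and $0$ in every fixed $L^q$. Substituting $\xi(sF)=F^2\xi(s)+\xi(F)$ into the definition of $\pi$ gives the first claim, and item 1 follows. For item 2, note that $\|\xi\|_8=O(\beta/\sqrt L)=o(1)$, and that $|\xi|=O(\beta/\lambda)$ on $W$.
\end{proof}

\section{A Polytope With the Moments of a Quartic Profile}\label{sec:block}

This section proves the following result.

\begin{theorem}[Exact Moment Matching]\label{thm:block}
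Let $\varphi\colon\R^L\to[0,1]$ satisfy $\|1-\varphi-p\pi\|_2\le p\,d^{-1/10}$. There is an $\exp(C\ell\ln^2\ell)$-polytope $K\subseteq\R^L$ such that $\ip{\ind_K-\varphi}Q=0$ for every polynomial $Q$ of degree at most $t$.
\end{theorem}

\subsection{A Random Polytope With a Prescribed Mean}

Let $B=4\sqrt L$. For $\nu\ge2$, let $\cA_\nu$ be the law of $a=v/b$, where $v$ is uniform on the unit sphere of $\R^L$, and $b$ is independent with $\Pr[b\le s]=(s/B)^\nu$ on $[0,B]$. Put $\kappa_\nu=4^{-\nu}\,\E(v_1)_+^\nu$. Conditioning on $v$ shows that, for all $z\in\R^L$ and $s>0$,
\begin{equation}\label{eq:power}
\Pr_{a\sim\cA_\nu}[\ip az>s]\le\kappa_\nu\,(R(z)/s)^\nu,\qquad\text{with equality if }R(z)\le4s .
\end{equation}
Jensen's inequality gives $\E(v_1)_+^\nu\ge L^{-\nu/2}/2$, and so $L^{-\nu}\le\kappa_\nu\le4^{-\nu}$.

The next lemma provides the threshold function. Its proof is in Appendix~\ref{app:profile}.

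\begin{lemma}[Threshold Function]\label{lem:profile}
There is a concave, non-increasing, piecewise linear $h\colon\R\to\R$ with at most $d^2+2$ pieces and the following properties. First, $h(s)\ge9/10$ for $s\le41/40$. Second, $\chi=\max(h,1/2)^{-\beta}$ satisfies
\[
\big|R^\beta\big(\E\chi(RF)+\tfrac12\big)-\pi(R)\big|\le1/d\qquad\text{whenever }|\ln R|\le1/\lambda .
\]
\end{lemma}

Let $n_1=\lceil1/\kappa_\lambda\rceil$. Draw $a\sim\cA_\beta$ and $a'_1,\dots,a'_{n_1}\sim\cA_\lambda$ independently, and set $M(z)=\max_j\ip{a'_j}z$. We use two kinds of random removed sets:
\[
\text{\emph{plain}: }\{z:\ip az>1\},\qquad\qquad\text{\emph{modulated}: }\{z:\ip az>h(M(z))\}.
\]
We can write $h(s)=\min_i(\alpha_i-\theta_is)$ with all $\theta_i\ge0$. The complement of a modulated set is therefore defined by the inequalities $\ip{a+\theta_ia'_j}z\le\alpha_i$, so it is a $(d^2+2)n_1$-polytope.

\begin{lemma}\label{lem:one}
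For $z\in W$, a plain set contains $z$ with probability $\kappa_\beta R^\beta$, and a modulated set contains $z$ with probability $\kappa_\beta(\pi(R)-R^\beta/2\pm2/d)$. A set $E$ of either kind satisfies $\E\,\gamma(E\cap W)^2\le2\kappa_\beta d^{-18}$.
\end{lemma}
\begin{proof}
The first claim is \eqref{eq:power}. Fix $z\in W$. By \eqref{eq:power} and a union bound,
\begin{equation}\label{eq:bad}
\Pr[M(z)>41/40]\le2e\,(40/41)^\lambda\le\kappa_\beta d^{-200}.
\end{equation}
The last step uses $C_1\ge200$ and $\ln(1/\kappa_\beta)\le(4+o(1))\beta\ln\ell$.

For $s\ge R/4$, we have $\Pr[M(z)\le s]=(1-\kappa_\lambda(R/s)^\lambda)^{n_1}$. This is within $2\kappa_\lambda$ of $\exp(-(R/s)^\lambda)=\Pr[RF\le s]$, because $|(1-x/n_1)^{n_1}-e^{-x}|\le1/n_1$ on $[0,n_1]$. For $s<R/4$, both distribution functions are at most $3\cdot4^{-\lambda}$, by monotonicity. Since $\chi$ is monotone with values in $[0,2^\beta]$, it follows that
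\[
|\E\chi(M(z))-\E\chi(RF)|\le3\cdot2^\beta4^{-\lambda}\le d^{-2}.
\]
Now condition on $M(z)$. If $M(z)\le41/40$, then by \eqref{eq:power} the modulated set contains $z$ with probability exactly $\kappa_\beta R^\beta\chi(M(z))$. Otherwise, this expression and the true probability both lie in $[0,1]$. Together with \eqref{eq:bad} and Lemma~\ref{lem:profile}, this proves the second claim.

For the last claim, draw $z,z'\sim\gamma$ independently. Except with probability $e^{-cL}$, we have $\ip z{z'}\le L/10$. If also $z,z'\in W$, then $R(z+z')\le3/2$. Outside the event in \eqref{eq:bad} for $z$ and for $z'$, the event $z,z'\in E$ forces $\ip a{z+z'}>9/5$. By \eqref{eq:power}, this has probability at most $\kappa_\beta(5/6)^\beta\le\kappa_\beta d^{-18}$. The excluded events have total probability at most $3\kappa_\beta d^{-200}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:block}}

Let $\bH(z)$ be the vector of orthonormal Hermite polynomials on $\R^L$ of degree at most $t$. Let $\bm(f)=\int f\,\bH\,d\gamma$ be the moment vector of $f$, so that $|\bm(f)|\le\|f\|_2$. For a unit vector $v$, put
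\[
\bu(v,b)=\E[\bH(z)\mid\ip vz=b],\qquad\text{and let }\mathcal I=[\sqrt\beta-1,\sqrt\beta+1].
\]
The following estimates are proved in Appendix~\ref{app:hermite}.

\begin{lemma}\label{lem:hermite}
\begin{enumerate}
\item $|\bH(z)|\le A$ on $W$.
\item $|\bu(v,b)|\le A^{1/2}$ and $|\partial_b\bu(v,b)|\le A^{1/2}$ for $|b|\le2\sqrt\beta$.
\item $\E_v\int_{\mathcal I}\bu(v,b)\bu(v,b)^\top db\succeq A^{-1/2}I$, where $v$ is uniform on the sphere.
\end{enumerate}
\end{lemma}

Let $n=2\lceil p/(2\kappa_\beta)\rceil$. Then $|n\kappa_\beta-p|\le p/d$ and $n\le L^\beta$. By \eqref{eq:shell},
\begin{equation}\label{eq:neg}
n\,\gamma(W^c)^{1/4}\le d^{-100}.
\end{equation}
Draw $n$ modulated sets and $n/2$ plain sets independently, and call them $E_i$. Write a plain set as $E_i=\{\ip{v_i}z>b_i\}$. Let $J$ be the set of plain indices with $b_i\in\mathcal I$, and let $\bu_i=\bu(v_i,b_i)$.

For a vector $y$ with $|y|\le A^{-5}$, define
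\[
E_i(y)=\{z:\ip{v_i}z>b_i-\ip y{\bu_i}\}\quad\text{for }i\in J,\qquad E_i(y)=E_i\quad\text{for }i\notin J.
\]
Let $K(y)$ be the complement of $\bigcup_iE_i(y)$, and let $S_y=\sum_i\ind_{E_i(y)}$. The set $K(y)$ is a polytope with at most $2n(d^2+2)n_1\le\exp(C\ell\ln^2\ell)$ facets. We establish three estimates, each of which holds with probability $1-o(1)$.

\paragraph{Step 1: the moments are approximately right.}
By Lemma~\ref{lem:one}, $|\E S_0(z)-p\pi|\le Cp/d$ on $W$. By independence and Lemmas~\ref{lem:one} and~\ref{lem:hermite},
\[
\E\big|\bm\big(\ind_W(S_0-\E S_0)\big)\big|^2\le A^2\sum_i\E\,\gamma(E_i\cap W)^2\le CA^2p\,d^{-18}=o(p^2/d^2).
\]
By \eqref{eq:neg} and Lemma~\ref{lem:pi}, $\|\ind_{W^c}(S_0-p\pi)\|_2\le p/d$. Chebyshev's inequality now gives
\begin{equation}\label{eq:s1}
|\bm(S_0)-\bm(p\pi)|\le Cp/d .
\end{equation}

\paragraph{Step 2: overlaps are negligible.}
Every shift satisfies $|\ip y{\bu_i}|\le1/\beta$, and $b_i\ge1$ for $i\in J$. So $E_i(y)\subseteq E_i^+$, where $E_i^+=\{\ip{v_i/b_i}z>1-1/\beta\}$ for plain sets and $E_i^+=E_i$ for modulated ones. The sets $E_i^+$ are independent and do not depend on $y$. By \eqref{eq:power} and Lemma~\ref{lem:one}, each contains a given $z\in W$ with probability at most $C\kappa_\beta$. Moreover,
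\[
0\le S_y-\ind_{K(y)^c}\le\sum_{i<j}\ind_{E_i^+\cap E_j^+},
\]
and on $W$ the right side has expectation at most $Cp^2$. Its integral over $W$ is therefore at most $p/(Ad)$ with probability $1-o(1)$. Using Lemma~\ref{lem:hermite} on $W$ and \eqref{eq:neg} outside it, we get
\begin{equation}\label{eq:s2}
|\bm(S_y)-\bm(\ind_{K(y)^c})|\le2p/d\qquad\text{simultaneously for all }|y|\le A^{-5}.
\end{equation}

\paragraph{Step 3: the shifts reach every direction.}
Let $G=\sum_{i\in J}\phi(b_i)\bu_i\bu_i^\top$. On $\mathcal I$, we have $b^\beta e^{-b^2/2}=\Theta((\beta/e)^{\beta/2})$. For a standard Gaussian $Z\in\R^L$, we have $\E(Z_1)_+^\beta=(\beta-1)!!/2$ and $\E|Z|^\beta=L(L+2)\cdots(L+\beta-2)=(1+o(1))L^{\beta/2}$. By Stirling's formula,
\[
\kappa_\beta=4^{-\beta}\,\frac{\E(Z_1)_+^\beta}{\E|Z|^\beta}=\Theta\big(B^{-\beta}(\beta/e)^{\beta/2}\big).
\]
The density of $b_i$ is $\beta b^{\beta-1}B^{-\beta}$. Hence its product with $\phi(b)$ is $\Theta(\sqrt\beta\,\kappa_\beta)$ throughout $\mathcal I$. Since $\phi\le e^{-\beta/3}\le d^{-33}$ on $\mathcal I$, Lemma~\ref{lem:hermite} gives
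\[
\E\sum_{i\in J}\phi(b_i)\le Cp\sqrt\beta,\qquad\E G\succeq cp\sqrt\beta\,A^{-1/2}I,\qquad\E\|G-\E G\|_F^2\le Cp\sqrt\beta\,A^2d^{-33}.
\]
Thus, with probability $1-o(1)$,
\begin{equation}\label{eq:s3}
\sum_{i\in J}\phi(b_i)\le pA\qquad\text{and}\qquad G\succeq(p/A)\,I .
\end{equation}

\paragraph{Step 4: a fixed point.}
Fix an outcome that satisfies \eqref{eq:s1}, \eqref{eq:s2} and \eqref{eq:s3}. Lowering the threshold $b_i$ by $\delta$, where $|\delta|\le1/\beta$, changes the moment vector of $E_i$ by
\[
\int_{b_i-\delta}^{b_i}\phi(s)\,\bu(v_i,s)\,ds .
\]
By Lemma~\ref{lem:hermite}, this is within $A\phi(b_i)\delta^2$ of $\delta\phi(b_i)\bu_i$. Summing over $J$ with $\delta=\ip y{\bu_i}$ gives
\[
|\bm(S_y)-\bm(S_0)-Gy|\le pA^3|y|^2\le pA^{-7}.
\]
Define $\be(y)=\bm(\ind_{K(y)^c})-\bm(1-\varphi)-Gy$. This function is continuous. Combining the last display with \eqref{eq:s1}, \eqref{eq:s2} and the hypothesis on $\varphi$, we get
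\[
|\be(y)|\le p\,(A^{-7}+C/d+d^{-1/10})\le pA^{-6}.
\]
By \eqref{eq:s3}, the map $y\mapsto-G^{-1}\be(y)$ sends the ball of radius $A^{-5}$ into itself. Brouwer's theorem gives a fixed point $y$, and at this point $\bm(\ind_{K(y)})=\bm(\varphi)$. \qed

\section{Polytopes That Imitate a Radial Function}\label{sec:assemble}

We now combine the blocks. The next theorem is the source of both lower bounds.

\begin{theorem}[The Hard Family]\label{thm:family}
Let $k=\exp(C\ell\ln^2\ell)$ and $\eta=d^{-t/5}$. There are a radial polynomial $\Psi$ on $\R^d$ and an index set $\cO$ of size $\lceil2^{d^{1/4}}\rceil$ such that the following hold for every $\mu\in\R^d$ with $|\mu|\le d^{-2}$.
\begin{enumerate}
\item The function $\psi_\mu(x)=\exp(-\Psi(x+\mu)-\ip\mu x)$ takes values in $[0,1]$, and $\|\psi_\mu-\frac12\|_1=o(1)$.
\item There are $k$-polytopes $K_{\mu,O}$, for $O\in\cO$, such that the functions $g_O=\ind_{K_{\mu,O}}-\psi_\mu$ satisfy $|\ip{g_O}1|\le\eta$ and $|\ip{g_O}{g_{O'}}|\le\eta$ for all $O\ne O'$.
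\end{enumerate}
\end{theorem}

\subsection{Choosing the Blocks}\label{sec:design}

A \emph{block} is a matrix $V\in\R^{d\times L}$ with orthonormal columns.

\begin{lemma}\label{lem:design}
There are weights $\omega_1,\dots,\omega_N=1\pm2d^{-1/2}$ and blocks $V_{O,i}$, for $O\in\cO$ and $i\le N$, with the following properties.
\begin{enumerate}
\item For $j\in\{0,2,4\}$, all $O$ and all $x\in\R^d$, we have $\frac1N\sum_i\omega_i|V_{O,i}^\top x|^j=\rho_j|x|^j$. The constants $\rho_j$ do not depend on $O$, and $\rho_0=1$ and $\rho_2=L/d$.
\item $\|V_{O,i}^\top V_{O',j}\|\le d^{-1/3}$ whenever $(O,i)\ne(O',j)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the span of the functions $U\mapsto|U^\top x|^j$ on blocks, over all $x$ and $j\in\{0,2,4\}$. These are polynomials of degree at most two in the entries of $UU^\top$, so the span has dimension $D\le d^4$. Let $\bv(U)$ list an orthonormal basis of it under the uniform measure on blocks. The span is invariant under rotations of $\R^d$, which act transitively on blocks. Hence $|\bv(U)|^2=D$ for every $U$.

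Draw uniform blocks $U_1,\dots,U_N$ independently, and put
\[
\widehat G=\frac1N\sum_i\bv(U_i)\bv(U_i)^\top,\qquad\be=\E\bv-\frac1N\sum_i\bv(U_i).
\]
Then $\E\|\widehat G-I\|_F^2\le D^2/N\le d^{-2}$ and $\E|\be|^2\le D/N\le d^{-6}$. So, with probability $1-o(1)$, we have $\widehat G\succeq I/2$ and $|\be|\le d^{-5/2}$. The weights $\omega_i=1+\ip{\bv(U_i)}{\widehat G^{-1}\be}$ then lie in the stated range and satisfy $\frac1N\sum_i\omega_i\bv(U_i)=\E\bv$. This is item 1 for the blocks $U_i$.

Let $\cO$ consist of independent uniformly random rotations, and set $V_{O,i}=OU_i$. Item 1 is preserved under rotation. Each entry of a matrix in item 2 is the inner product of two independent uniform unit vectors. Its absolute value exceeds $d^{-1/3}/L$ with probability at most $2\exp(-d^{1/3}/(2L^2))$. A union bound over the $(|\cO|NL)^2$ entries proves item 2.
\end{proof}

\subsection{Decoupling Nearly Orthogonal Blocks}\label{sec:decouple}

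The blocks far outnumber the dimension, so together they determine the projection onto any one of them. The next lemma holds because each block removes so little mass.

\begin{lemma}\label{lem:decouple}
Let $V_0,\dots,V_m$ be blocks with $m\le2N$ and $\|V_i^\top V_j\|\le d^{-1/3}$ for $i\ne j$. Put $z_i=V_i^\top x$, where $x\sim\cN(0,I_d)$. Let $e_1,\dots,e_m\colon\R^L\to[0,1]$ satisfy $\|e_i\|_1\le2p$. Let $\Delta\colon\R^L\to[-1,1]$ be orthogonal to all polynomials of degree at most $t$. Then
\[
\Big|\E\Big[\Delta(z_0)\prod_{i=1}^m(1-e_i(z_i))\Big]\Big|\le2^9d^{-t/4}.
\]
\end{lemma}
\begin{proof}
Let $r=\lceil\ell^2\rceil$, $\sigma=2\sqrt r\,d^{-1/3}$ and $q=d^{1/10}$. For $T\subseteq[m]$, write $e_T=\prod_{i\in T}e_i(z_i)$ and $z_T=(z_i)_{i\in T}$.

Suppose $|T|\le r$ and $i\notin T$. A vector $u=\sum_{j\in T}V_jc_j$ satisfies $|u|^2\ge(1-rd^{-1/3})\sum_j|c_j|^2$ and $|V_i^\top u|\le d^{-1/3}\sum_j|c_j|$. Hence $|V_i^\top u|\le\sigma|u|$, and Fact~\ref{fact:hyper} applies to $z_i$ and $z_T$.

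Apply item 1 of that fact repeatedly, using $\|f\|_{1+\sigma}\le\|f\|_1^{1/(1+\sigma)}$ for $[0,1]$-valued $f$. This gives $\E e_T\le(2p)^{|T|(1-r\sigma)}$. Since $(2p)^{-(r\sigma+1/q)}\le2$, we obtain
\[
\E e_T\le(\E e_T)^{1-1/q}\le(4p)^{|T|}.
\]
The function $\Delta$ has components only in chaoses of order greater than $t$. Items 2 and 3 of Fact~\ref{fact:hyper} therefore give
\[
\big\|\E[\Delta(z_0)\mid z_T]\big\|_q\le\sum_{j>t}(\sqrt q\,\sigma)^j\le d^{-t/4}.
\]
By H\"older's inequality, $|\E[\Delta(z_0)e_T]|\le d^{-t/4}(4p)^{|T|}$.

Finally, the Bonferroni inequalities state that
\[
\Big|\prod_i(1-e_i)-\sum_{|T|<r}(-1)^{|T|}e_T\Big|\le\sum_{|T|=r}e_T .
\]
There are at most $(2N)^j/j!$ sets of size $j$, and $8Np=8\ln2$. So the quantity in the lemma is at most $2^8d^{-t/4}+(8\ln2)^r/r!$. The last term is at most $e^{-\ell^2}\le d^{-t}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:family}}

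\paragraph{Factoring the radial function.}
Take the blocks of Lemma~\ref{lem:design}, and define
\[
\Psi(x)=p\sum_i\omega_i\,\pi\big(R(V_{O,i}^\top x)\big).
\]
By Lemmas~\ref{lem:pi} and~\ref{lem:design}, $\Psi$ is radial and does not depend on $O$. Fix $\mu$, and put $\mu_{O,i}=V_{O,i}^\top\mu$. For $z\in\R^L$, define
\[
T_{O,i}(z)=\omega_i\Big[p\,\pi\big(R(z+\mu_{O,i})\big)+\frac d{LN}\ip{\mu_{O,i}}z\Big],\qquad\varphi_{O,i}=e^{-T_{O,i}}.
\]
Polarizing the case $j=2$ of Lemma~\ref{lem:design} gives $\ip\mu x=\frac d{LN}\sum_i\omega_i\ip{\mu_{O,i}}{V_{O,i}^\top x}$. Consequently,
\begin{equation}\label{eq:factor}
\psi_\mu(x)=\prod_i\varphi_{O,i}(V_{O,i}^\top x)\qquad\text{for every }O\in\cO .
\end{equation}

We check that each factor meets the hypothesis of Theorem~\ref{thm:block}. Let $R'=R(z+\mu_{O,i})$. Since $R'\le1+|\xi(R')|$, Lemma~\ref{lem:pi} gives $|z|\le C\sqrt L\,\pi(R')$. The linear term in $T_{O,i}$ is therefore at most $Cp\,\pi(R')/d$ in absolute value, so
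\[
T_{O,i}=p\,\pi(R')\,\big(1+O(d^{-1/2})\big)\ge0 .
\]
Also, $\xi(R')-\xi(R)=\frac\beta{2L}(2\ip z{\mu_{O,i}}+|\mu_{O,i}|^2)$ has $L^8$ norm $O(d^{-2})$. It follows that $\|T_{O,i}-p\pi\|_4\le Cp\,d^{-1/2}$. Using $|1-e^{-T}-T|\le T^2$ for $T\ge0$, we conclude that
\[
0\le\varphi_{O,i}\le1,\qquad\|1-\varphi_{O,i}-p\pi\|_2\le p\,d^{-1/10},\qquad\|1-\varphi_{O,i}\|_1\le2p .
\]
Moreover, $\|T_{O,i}-p\|_2=o(p)$ uniformly in $i$. Summing over the $N$ blocks gives $\|\ln\psi_\mu+\ln2\|_2=o(1)$, which proves item 1.

\paragraph{Replacing the factors.}
Let $K_{O,i}\subseteq\R^L$ be the polytope that Theorem~\ref{thm:block} provides for $\varphi_{O,i}$. Matching in degree zero gives $\gamma(K_{O,i}^c)\le2p$. Define
\[
K_{\mu,O}=\{x\in\R^d:V_{O,i}^\top x\in K_{O,i}\text{ for all }i\le N\}.
\]
This is a $k$-polytope. By \eqref{eq:factor}, with each function evaluated on its own block,
\[
g_O=\sum_{i=1}^N\big(\ind_{K_{O,i}}-\varphi_{O,i}\big)\prod_{j<i}\ind_{K_{O,j}}\prod_{j>i}\varphi_{O,j}.
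\]
Lemma~\ref{lem:decouple} applies to each summand. It still applies after we multiply the summand by $\ind_{K_{\mu,O'}}$ for some $O'\ne O$. It also applies after we multiply by $\psi_\mu$, if we factor $\psi_\mu$ over the blocks of $O'$ using \eqref{eq:factor}. Hence $|\ip{g_O}1|$ and $|\ip{g_O}{g_{O'}}|$ are both at most $2N\cdot2^9d^{-t/4}$. This is at most $\eta$ because $t\to\infty$. \qed

\section{Statistical Query Lower Bounds}\label{sec:sq}

\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ such that the following holds for all sufficiently large $d$. Let
\[
k=\exp\big(C\ln d\,(\ln\ln d)^2\big),\qquad\tau=\exp\big(-c\,(\ln d)^2/\ln\ln d\big).
\]
Consider any randomized algorithm that makes at most $2^{d^{1/5}}$ queries to $\STAT(\tau)$.
\begin{enumerate}
\item \textbf{(Estimation)} There are a mean $\mu$ with $|\mu|=d^{-2}$, a $k$-polytope $S^\star$ of mass at least $0.49$ under $\cN(\mu,I_d)$, and valid oracle answers for the truncated distribution, such that the output $\widehat\mu$ satisfies $|\widehat\mu-\mu|<d^{-2}$ with probability at most $1/2+o(1)$.
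\item \textbf{(Learning)} There are a $k$-polytope $K$ and valid oracle answers for the examples $(x,\ind_K(x))$, with $x\sim\cN(0,I_d)$, such that the output hypothesis has error at most $0.49$ with probability $o(1)$.
\end{enumerate}
Both statements also hold, with the same parameters, in every dimension larger than $d$.
\end{theorem}

\begin{proof}
It suffices to treat $\tau=d^{-t/11}$, for which $\tau^2\ge50\eta$. In each part we fix a reference distribution. The oracle returns the reference expectation whenever that is a valid answer, and the true expectation otherwise. Call an instance \emph{exposed} by a query if the reference answer is not valid for it.

We will show that each query exposes at most $50/\tau^2$ of the instances indexed by $\cO$. Fix the algorithm's random bits and run it on reference answers. Its queries, together with one further query, then expose at most a
\[
\frac{(2^{d^{1/5}}+1)\cdot50}{\tau^2\,|\cO|}=o(1)
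\]
fraction of the instances. On every other instance, the real run coincides with the reference run. It therefore suffices to show that the output of the reference run is inaccurate. Averaging over the random bits and the instances then gives one fixed instance as claimed.

\paragraph{Estimation.}
The reference distribution $P_0$ has density proportional to $\exp(-|x|^2/2-\Psi(x))$. Fix a vector $\mu_0$ of length $d^{-2}$. For $\mu\in\{\mu_0,-\mu_0\}$ and $O\in\cO$, let $P_{\mu,O}$ be $\cN(\mu,I_d)$ truncated to $S^\star=K_{\mu,O}+\mu$. By Theorem~\ref{thm:family}, this set has mass $\gamma(K_{\mu,O})=1/2+o(1)$.

If $x$ has density proportional to $\psi_\mu$ with respect to $\gamma$, then $x+\mu\sim P_0$. This holds for both values of $\mu$. For a query $q$, put $\widetilde q(x)=q(x+\mu)-\E_{P_0}q$. Then $|\widetilde q|\le2$ and $\ip{\widetilde q}{\psi_\mu}=0$, so
\[
\E_{P_{\mu,O}}q-\E_{P_0}q=\frac{\ip{\widetilde q}{g_O}}{\gamma(K_{\mu,O})}.
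\]
Lemma~\ref{lem:count}, applied to $\frac52\widetilde q$, bounds the number of exposed instances for each $\mu$. The output of the reference run is at distance less than $d^{-2}$ from at most one of $\mu_0$ and $-\mu_0$. This proves part 1.

\paragraph{Learning.}
The instances are the polytopes $K_{0,O}$. The reference distribution draws $x\sim\gamma$ and gives it the label $1$ with probability $\psi_0(x)$. For a query $q$, the true and reference expectations differ by $\ip{q(\cdot,1)-q(\cdot,0)}{g_O}$, so Lemma~\ref{lem:count} applies again.

Use the further query to measure the error of the output hypothesis. Under the reference distribution, every hypothesis has error at least $\E\min(\psi_0,1-\psi_0)=1/2-o(1)$. On each unexposed instance, the error is therefore at least $1/2-o(1)-\tau>0.49$. This proves part 2.

\paragraph{Larger dimensions.}
Append independent standard Gaussian coordinates that the polytopes ignore. Averaging a query, or the error of a hypothesis, over these coordinates gives a query on the original ones.
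\end{proof}

To deduce Informal Theorems~\ref{inf:est} and~\ref{inf:pac}, let $d_0$ be the largest integer with $\exp(C\ln d_0(\ln\ln d_0)^2)\le k$, and apply Theorem~\ref{thm:main} to $d_0$. Then $\ln d_0=\Theta(\ln k/(\ln\ln k)^2)$. So $d_0\le k\le d$ and $d_0^{-2}>1/k$, and both $1/\tau$ and $2^{d_0^{1/5}}$ are at least $k^{\Omega(\log k/(\log\log k)^5)}$.

\appendix
\section{Proofs Deferred From the Main Body}\label{app}

\subsection{Proof of Lemma~\ref{lem:profile}: The Threshold Function}\label{app:profile}

For $s>0$, let $\chi_\star(s)=s^{-\beta}\pi_0(s)-\frac12$. By the definition of $\pi$,
\begin{equation}\label{eq:ideal}
R^\beta\big(\E\chi_\star(RF)+\tfrac12\big)=\pi(R)\qquad\text{for all }R>0 .
\end{equation}
We look for an admissible $\chi$ that has almost the same expectation as $\chi_\star$.

\paragraph{Step 1: concavity near $s=1$.}
Put $r=\beta\ln s$. As a function of $r$, $\chi_\star$ converges in $C^2([-1,1])$ to $e^{-r}(1+2r+4r^2)-\frac12$. At $r=0$ this limit equals $1/2$, and its logarithm has first derivative $2$ and second derivative $6$.

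Call a function $\delta$ \emph{small} if it is $C^1$ and piecewise $C^2$, and if it and its first two $r$-derivatives are uniformly $o(1)$. There is an absolute $r_0\in(0,1)$ such that, for every small $\delta$, the function $\vartheta=\ln(\chi_\star+\delta)$ satisfies
\[
\tfrac14\le e^\vartheta\le1,\qquad1\le\vartheta'\le3,\qquad\vartheta''\ge1\qquad\text{for }|r|\le r_0 .
\]
Here the derivatives are taken in $r$. We fix $C_1=\max(200,40/r_0)$.

Let $s_\pm=e^{\pm r_0/\beta}$. On $[s_-,s_+]$, define $h_\delta=e^{-\vartheta/\beta}$. Then $1\le h_\delta\le1+o(1)$, and
\[
\frac{dh_\delta}{ds}=-\frac{\vartheta'h_\delta}s\in[-4,0],\qquad\frac{d^2h_\delta}{ds^2}=\frac{h_\delta}{s^2}\big(\vartheta'+\vartheta'^2-\beta\vartheta''\big)\le0 .
\]
Extend $h_\delta$ by a constant to the left of $s_-$, and by its tangent line to the right of $s_+$. The extension is concave and non-increasing, and $h_\delta(s)\ge1-4(s-1)_+$ for all $s$. In particular, $h_\delta(s)\ge9/10$ for $s\le41/40$.

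Let $\chi_\delta=\max(h_\delta,1/2)^{-\beta}$. It equals $\chi_\star+\delta$ on $[s_-,s_+]$. Since $\max(1-4(s-1),1/2)\ge s^{-8}$ for $s\ge1$, it also satisfies $\chi_\delta(s)\le\max(1,s)^{8\beta}$.

\paragraph{Step 2: the error of the extension.}
Change variables to $w=s^{-\lambda}$. When $s=RF$, the variable $w$ has density $\theta e^{-\theta w}$, where $\theta=R^\lambda\in[1/e,e]$. The interval $[s_-,s_+]$ becomes $[w_0,1/w_0]$, with $w_0=\ell^{-C_1r_0}\le\ell^{-40}$.

We will choose $\delta$ supported on $w_0\le w\le1$ and vanishing, together with its first derivative, at both endpoints. The extension beyond $[s_-,s_+]$ then does not depend on $\delta$. In particular, neither does the function $\mathcal E=\chi_\delta-\chi_\star$ on $[0,w_0]$. On that interval, $\chi_\delta\le w^{-8\beta/\lambda}\le w^{-1/2}$ and $|\chi_\star|\le C\beta^2$. Hence
\[
\int_0^{w_0}|\mathcal E|\,dw\le C\ell^{-20}.
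\]
For $w\ge1/w_0$, we have $|\chi_\delta-\chi_\star|\le C\beta^2w$. This range therefore contributes at most $d^{-3}$ to $|\E(\chi_\delta-\chi_\star)(RF)|$.

\paragraph{Step 3: cancelling the error.}
Let $m=\lceil\ell\rceil$ and $\zeta(w)=(w-w_0)(1-w)$. The bilinear form $(q,Q)\mapsto\int_{w_0}^1\zeta^2qQ\,dw$ is positive definite on polynomials of degree at most $m$. So there is a unique such polynomial $q$ with
\begin{equation}\label{eq:cancel}
\int_{w_0}^1\zeta^2qQ\,dw=-\int_0^{w_0}\mathcal EQ\,dw\qquad\text{for all }Q\text{ of degree at most }m .
\end{equation}
Take $\delta=\zeta^2q$ on $[w_0,1]$, and $\delta=0$ elsewhere.

We check that $\delta$ is small. Let $q_{\max}=\max_{[0,1]}|q|$. By A.~A.~Markov's inequality, $|q|\ge q_{\max}/2$ on a subinterval of $[0,1]$ of length $1/(4m^2)$. On the third quarter of this subinterval, both factors of $\zeta$ are at least $1/(16m^2)$. Taking $Q=q$ in \eqref{eq:cancel} gives
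\[
c\,m^{-10}q_{\max}^2\le C\ell^{-20}q_{\max},\qquad\text{so}\qquad q_{\max}\le C\ell^{-10}.
\]
By Markov's inequality again, $\delta$ and its first two $w$-derivatives are $O(\ell^{-6})$. Since $\partial_r=-(\lambda/\beta)\,w\,\partial_w$ and $\lambda/\beta=O(\ln\ell)$, the function $\delta$ is small.

By \eqref{eq:cancel}, $\chi_\delta-\chi_\star$ is orthogonal on $[0,1]$ to every polynomial in $w$ of degree at most $m$. Its $L^1$ norm there is at most $1$. Subtracting the degree-$m$ Taylor polynomial of $\theta e^{-\theta w}$ gives
\[
\Big|\int_0^1(\chi_\delta-\chi_\star)\,\theta e^{-\theta w}\,dw\Big|\le\frac{e^{m+2}}{(m+1)!}\le d^{-3}.
\]
The two functions agree for $1\le w\le1/w_0$. Together with Step 2, this gives $|\E\chi_\delta(RF)-\E\chi_\star(RF)|\le2d^{-3}$.

\paragraph{Step 4: finitely many pieces.}
Let $h$ interpolate $h_\delta$ linearly on $d^2$ equal subintervals of $[s_-,s_+]$, and let $h=h_\delta$ elsewhere. Then $h$ is concave and non-increasing, has at most $d^2+2$ pieces, and satisfies $h(s)\ge9/10$ for $s\le41/40$. On $[s_-,s_+]$, both functions are at least $1$ and they differ by at most $Cd^{-2}$. Hence $|\chi-\chi_\delta|\le C\beta d^{-2}$ everywhere. The lemma follows from \eqref{eq:ideal} and $R^\beta\le2$. \qed

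\subsection{Proof of Lemma~\ref{lem:hermite}: Hermite Estimates}\label{app:hermite}

The choice of $t$ ensures that $(2L^3)^t\le A^{1/2}$. Let $\mathrm H_j$ be the orthonormal univariate Hermite polynomials. For a standard Gaussian $g$, we have $\sqrt{j!}\,\mathrm H_j(b)=\E(b+ig)^j$. Hence $|\mathrm H_j(b)|\le(|b|+\sqrt j)^j$. Also, $\mathrm H_j'=\sqrt j\,\mathrm H_{j-1}$.

On $W$, each coordinate of $z$ is at most $2\sqrt L$ in absolute value. So each of the at most $(L+1)^t$ entries of $\bH(z)$ is at most $(3\sqrt L)^t$ in absolute value. This proves item 1.

Now fix a unit vector $y$. The chaos components of the polynomial $\ip y{\bH}$ correspond to symmetric tensors $T_0,\dots,T_t$ with $\sum_j\|T_j\|_F^2=1$. In these terms,
\[
Q_v(b):=\ip y{\bu(v,b)}=\sum_{j\le t}\ip{T_j}{v^{\otimes j}}\,\mathrm H_j(b).
\]
Item 2 follows from Cauchy--Schwarz and the bounds on $\mathrm H_j$ and $\mathrm H_j'$.

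For item 3, let $Z$ be a standard Gaussian in $\R^L$. The component of $\ip{T_j}{Z^{\otimes j}}$ in the $j$-th chaos has squared norm $j!\,\|T_j\|_F^2$. Therefore
\[
\E_v\ip{T_j}{v^{\otimes j}}^2=\frac{\E\ip{T_j}{Z^{\otimes j}}^2}{\E|Z|^{2j}}\ge\frac{\|T_j\|_F^2}{(2L)^j},\qquad\text{so}\qquad\E_v\|Q_v\|_2^2\ge(2L)^{-t}.
\]
Expand $Q_v$ in Legendre polynomials on $\mathcal I$. The $j$-th Legendre polynomial is at most $(2\max(1,|x|))^j$ in absolute value at $x$. Hence, for every real $b$,
\[
|Q_v(b)|\le(t+1)\big(2+2|b-\sqrt\beta|\big)^t\Big(\int_{\mathcal I}Q_v^2\Big)^{1/2}.
\]
Taking Gaussian $L^2$ norms and using $t\le\ell$ gives $\|Q_v\|_2^2\le L^{2t}\int_{\mathcal I}Q_v^2$. We conclude that $\E_v\int_{\mathcal I}Q_v^2\ge(2L^3)^{-t}\ge A^{-1/2}$, which is item 3. \qed

\end{document}
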